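\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]

\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\numberwithin{equation}{section}

\begin{document}

\title{Maximal sections of convex bodies in John's position}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all $1\leqslant k\leqslant n$, we find the largest possible volume of a $k$-dimensional central section of a convex body in John's position in $\R^n$, together with the cases of equality. In particular, the largest $k$-dimensional central sections of the regular simplex are those containing $k$ vertices. The estimate extends, and remains optimal, for affine subspaces which are not farther from the origin than the $k$-dimensional faces of the simplex. We also obtain the optimal estimate for distant subspaces. The two results cover all distances as soon as $k$ and $n-k$ exceed an absolute constant.
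\end{abstract}

\maketitle

\section{Introduction and notation}\label{sec:Intro}

Let $S_n\subseteq\R^n$ be the regular simplex circumscribed about the Euclidean unit ball $B_2^n$. We write $|\cdot|$ for volume in the appropriate dimension and $G_{n,k}$ for the set of $k$-dimensional linear subspaces of $\R^n$. By the work of Ball \cite{B91,B92}, no $k$-dimensional section of $S_n$ is larger than a $k$-dimensional face. These faces lie at distance
$$
d_{n,k}=\sqrt{\frac{n(n-k)}{k+1}}
$$
from the origin, so the problem changes if the section has to be central. Webb \cite{We96} proved that the largest central hyperplane sections contain $n-1$ vertices. In his thesis \cite{WeT} he considered the corresponding question for $F\in G_{n,k}$, namely whether
\begin{equation}\label{eq:Webb}
|S_n\cap F|\leqslant\frac{(n(n+1))^{k/2}}{k!}\sqrt{\frac{n+1}{n+1-k}},
\end{equation}
and settled the case $k=2$. The right-hand side is the volume of a central section through $k$ vertices.

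Dirksen \cite[Theorem 4]{D17} obtained \eqref{eq:Webb} under an additional hypothesis on $F$, which requires every vertex to be sufficiently close to the subspace, and gave a weaker bound without it. For hyperplanes at distance at most $d_{n,n-1}=1$ from the origin, the maximal sections are given in \cite[Theorem 2]{D17}; see also \cite{BP26} for a different approach in a smaller range. K\"onig \cite{K21,K23} showed that, for $n\geqslant5$, the maximal hyperplane sections at a given distance $d>d_{n,2}$ are parallel to a facet.

The simplex $S_n$ is in John's position, which means that $B_2^n$ is its inscribed ellipsoid of maximal volume. Sections of arbitrary convex bodies $K\subseteq\R^n$ in this position were studied by Alonso-Guti\'errez and Brazitikos. Their main estimate \cite[Theorem 1.1]{AB} states that, for $F\in G_{n,k}$,
\begin{equation}\label{eq:ABcentral}
|K\cap F|\leqslant\frac{(n(n+1))^{k/2}}{k!}\,(k+1)^{\frac{k+1}{2(n+1)}},
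\end{equation}
and that, for a $k$-dimensional affine subspace $F$ at distance $d$ from the origin,
\begin{equation}\label{eq:ABaffine}
|K\cap F|\leqslant\frac{(n(n+1))^{k/2}}{k!}\sqrt{\nu},\qquad\text{where}\quad\nu=\frac{n(n+1)}{n+d^2}.
\end{equation}
Further estimates, under conditions on the contact points of $K$, were found in \cite{ABC25}. Our first theorem replaces \eqref{eq:ABcentral} and, for $d\leqslant d_{n,k}$, \eqref{eq:ABaffine} by the optimal bounds.

\begin{thm}\label{thm:Near}
Let $1\leqslant k\leqslant n$, let $K\subseteq\R^n$ be a convex body in John's position, and let $F$ be a $k$-dimensional affine subspace at distance $d\leqslant d_{n,k}$ from the origin. Then
\begin{equation}\label{eq:Near}
|K\cap F|\leqslant\frac{(n(n+1))^{k/2}}{k!}\sqrt{\frac{n(n+1)}{n(n+1-k)-kd^2}}.
\end{equation}
In particular, for every $F\in G_{n,k}$,
\begin{equation}\label{eq:Central}
|K\cap F|\leqslant\frac{(n(n+1))^{k/2}}{k!}\sqrt{\frac{n+1}{n+1-k}}.
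\end{equation}
Equality holds in \eqref{eq:Near} if and only if $K\cap F$ is a simplex whose vertices can be labelled $x_0,\dots,x_k$ so that
\begin{equation}\label{eq:Vertices}
\Vert x_1\Vert_2=\dots=\Vert x_k\Vert_2=n\qquad\text{and}\qquad\langle x_i,x_l\rangle=-n\quad(0\leqslant i<l\leqslant k).
\end{equation}
For every $d\in[0,d_{n,k}]$, equality is attained by a section of $S_n$.
\end{thm}

This answers Webb's question for every $k$.

\begin{cor}\label{cor:Simplex}
Inequality \eqref{eq:Webb} holds for all $1\leqslant k\leqslant n$ and all $F\in G_{n,k}$, with equality if and only if $F$ contains $k$ vertices of $S_n$. More generally, the largest $k$-dimensional sections of $S_n$ at a given distance $d\leqslant d_{n,k}$ are those spanned by $k$ vertices and a point of the opposite face.
\end{cor}

\begin{rmk}
Since $x\mapsto-\log(1-kx)$ is strictly convex on $[0,\frac1{k+1}]$, the bound \eqref{eq:Central} is strictly smaller than \eqref{eq:ABcentral} whenever $k<n$. For $k=\lfloor n/2\rfloor$ their quotient is of order $n^{-1/4}$. The bound \eqref{eq:Near} equals \eqref{eq:ABaffine} divided by $\sqrt{\nu-k}$, and $\nu-k>1$ for $d<d_{n,k}$.
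\end{rmk}

\begin{rmk}
The remaining assertion of \cite[Theorem 1.1]{AB} is the bound $|K\cap F|\leqslant(n/k)^{k/2}2^k$ for centrally symmetric $K$ and $F\in G_{n,k}$. It cannot be improved (compare \cite{ABC25}). Indeed, for $k<n$ the vectors $\pm\sqrt{k/n}\,e_i\pm\sqrt{1-k/n}\,e_l$, $i\leqslant k<l$, satisfy John's conditions \eqref{eq:John} with equal weights. The polytope circumscribed about $B_2^n$ at these points meets $\R^k$ in the cube $\sqrt{n/k}\,[-1,1]^k$.
\end{rmk}

Beyond the distance $d_{n,k}$ a different family of bodies appears. A convex body in John's position lies in $nB_2^n$, so only distances $d<n$ are of interest. For $1\leqslant k\leqslant n-1$ and $d_{n,k}<d<n$ we define
$$
r_{n,k}(d)=(n-d)\sqrt{\frac{d-1}{k\big(k(d+1)-2(n-d)\big)}}.
$$

\begin{thm}\label{thm:Far}
Let $1\leqslant k\leqslant n-1$ and $d_{n,k}<d<n$. There are a convex body in John's position in $\R^n$ and a $k$-dimensional affine subspace at distance $d$ from the origin whose intersection is a regular simplex of inradius $r_{n,k}(d)$. Furthermore, for every convex body $K\subseteq\R^n$ in John's position and every $k$-dimensional affine subspace $F$ at distance $d$ from the origin, the following hold.
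\begin{enumerate}
\item[(a)] $\displaystyle|K\cap F|^{1/k}\leqslant\frac{\sqrt{n^2-d^2}}{k}\,|S_k|^{1/k}$.
\item[(b)] If $n-d\leqslant\frac{k(d+1)}{100}$, then we have the optimal estimate
$$
|K\cap F|^{1/k}\leqslant r_{n,k}(d)\,|S_k|^{1/k}.
$$
\end{enumerate}
\end{thm}

The hypothesis in (b) is often automatic.

\begin{cor}\label{cor:AllDistances}
If $\min\{k,n-k\}\geqslant2\cdot10^4$, then Theorems \ref{thm:Near} and \ref{thm:Far} determine the maximum of $|K\cap F|$ for every distance $d\in[0,n)$. If $k=n-1$ and $99\leqslant d<n$, the maximum is attained by a section of $S_n$ parallel to a facet.
\end{cor}

\begin{rmk}
For large $n$, the second assertion extends K\"onig's range $d>\sqrt{n(n-2)/3}$ to $d\geqslant99$, and it applies to all bodies in John's position. The quotient of the volume bound given by (a) and the bound \eqref{eq:ABaffine} is
$$
\Big(\frac{\nu-1}{k}\Big)^{k/2}\Big(\frac{k+1}{\nu}\Big)^{(k+1)/2},
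$$
which is less than $1$ by the arithmetic-geometric mean inequality. Thus \eqref{eq:ABaffine} is improved at every distance $d<n$ other than $d_{n,k}$, where it is already optimal.
\end{rmk}

\begin{rmk}
When $k$ or $n-k$ is small, we do not determine the maximum in the range $d_{n,k}<d<\frac{100n-k}{k+100}$, and there we only have (a). The constant $100$ has not been optimized, but some restriction in (b) is necessary. A tangent to the unit circle near the midpoint of a side of $S_2$, moved slightly outwards, cuts a chord of length close to $\sqrt3$, whereas $r_{2,1}(d)|S_1|<2/\sqrt3$.
\end{rmk}

As in \cite{B91}, \cite{D17} and \cite{AB}, the proof of Theorem \ref{thm:Near} passes to a cone in dimension $k+1$ and uses the Brascamp-Lieb inequality. Those papers apply it to the decomposition of the identity inherited from $K$. We add one vector to this decomposition and change all the exponents and functions accordingly. (Choices of exponents other than John's are also studied in \cite{AS26}.) The proof of Theorem \ref{thm:Far} estimates the ellipsoids inscribed in the section, following the idea of \cite{B92}. The special case \eqref{eq:Webb} is a bound for an isotropic log-concave density at its barycenter, and so it is related to the sharp bound for the isotropic constant announced in \cite{O26}. We make no use of that result.

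\section{Preliminaries}\label{sec:Preliminaries}

\subsection{John's position}
By John's theorem \cite{J48} and its converse \cite{B92}, a convex body $K\supseteq B_2^n$ is in John's position exactly when there are $u_1,\dots,u_m\in\partial K\cap S^{n-1}$ and $c_1,\dots,c_m>0$ with
\begin{equation}\label{eq:John}
\sum_{j=1}^mc_ju_j\otimes u_j=I_n\qquad\text{and}\qquad\sum_{j=1}^mc_ju_j=0.
\end{equation}
In this case $\sum_jc_j=n$, $K\subseteq nB_2^n$, and $\langle x,u_j\rangle\leqslant1$ for all $x\in K$ and all $j$.

\subsection{Brascamp-Lieb inequality}
We need the inequality of \cite{BL76} in the geometric form due to Ball \cite{B89,B91}.

\begin{thm}\label{thm:BL}
Let $\theta_i$ be finitely many unit vectors in a Euclidean space $H$ and let $p_i>0$ satisfy $\sum_ip_i\theta_i\otimes\theta_i=I_H$. If $f_i:\R\to[0,\infty)$ are integrable, then
$$
\int_H\prod_if_i(\langle x,\theta_i\rangle)^{p_i}\,dx\leqslant\prod_i\Big(\int_\R f_i\Big)^{p_i}.
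$$
\end{thm}

It will be applied through the following consequence.

\begin{lemma}\label{lem:BLcone}
Let $z_i\in H\setminus\{0\}$ be finitely many vectors spanning $H$, and let $a_i,\lambda_i>0$. Set $A=\sum_ia_iz_i\otimes z_i$, $r_i=\Vert A^{-1/2}z_i\Vert_2$ and $\xi=\sum_ia_i\lambda_iz_i$. Then
$$
\int_{\{y\in H\,:\,\langle y,z_i\rangle\geqslant0\ \forall i\}}e^{-\langle y,\xi\rangle}\,dy\leqslant\frac1{\sqrt{\det A}}\prod_i\Big(\frac{r_i}{\lambda_i}\Big)^{a_ir_i^2}.
$$
\end{lemma}

\begin{proof}
Substitute $y=A^{-1/2}x$ and use Theorem \ref{thm:BL} with $\theta_i=A^{-1/2}z_i/r_i$, $p_i=a_ir_i^2$ and $f_i(t)=e^{-\lambda_it/r_i}\chi_{[0,\infty)}(t)$.
\end{proof}

\subsection{The regular simplex}
The vertices of $S_k$ have norm $k$ and mutual scalar products $-k$, and
$$
|S_k|=\frac{(k(k+1))^{k/2}\sqrt{k+1}}{k!}.
$$
The next theorem is due to Ball \cite{B91}, and its equality case to Barthe \cite{Ba98}.

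\begin{thm}\label{thm:VolumeRatio}
If $M\subseteq\R^k$ is a convex body in John's position, then $|M|\leqslant|S_k|$, with equality only if $M$ is an orthogonal image of $S_k$.
\end{thm}

\section{General setting}\label{sec:Setting}

This section recalls the passage to a cone, in the notation of \cite{AB}. Let $K\subseteq\R^n$ be in John's position, with $u_j$ and $c_j$ as in \eqref{eq:John}. Let $F$ be a $k$-dimensional affine subspace which meets $K$ and lies at distance $d$ from the origin. Put
$$
C=\{x\in\R^n:\langle x,u_j\rangle\leqslant1\ \ \forall j\},\qquad
v_j=\sqrt{\frac n{n+1}}\Big(-u_j,\frac1{\sqrt n}\Big),\qquad\delta_j=\frac{n+1}nc_j.
$$
Then $K\subseteq C$, the $v_j$ are unit vectors in $\R^{n+1}$, and \eqref{eq:John} is equivalent to
$$
\sum_j\delta_jv_j\otimes v_j=I_{n+1},\qquad\sum_j\delta_jv_j=(0,\sqrt{n+1}).
$$
Let $H$ be the $(k+1)$-dimensional linear span of $F\times\{\sqrt n\}$, let $P_H$ be the orthogonal projection onto $H$, and let $J=\{j:P_Hv_j\neq0\}$. For $j\in J$ define
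\begin{itemize}
\item $s_j=1/\Vert P_Hv_j\Vert_2\geqslant1$,
\item $w_j=s_jP_Hv_j$, which is a unit vector,
\item $\kappa_j=\delta_j/s_j^2$.
\end{itemize}
Projecting the last two identities onto $H$ gives
\begin{equation}\label{eq:Projected}
\sum_{j\in J}\kappa_jw_j\otimes w_j=I_H,\qquad\xi:=\sum_{j\in J}\kappa_js_jw_j=P_H(0,\sqrt{n+1}).
\end{equation}
Finally, let $L=\{y\in H:\langle y,w_j\rangle\geqslant0\ \ \forall j\in J\}$. For a nonempty compact convex set $M\subseteq F$, write $\widetilde M=\{\lambda(x,\sqrt n):\lambda\geqslant0,\ x\in M\}$.

\begin{lemma}\label{lem:Cone}
We have $\Vert\xi\Vert_2^2=\nu=\frac{n(n+1)}{n+d^2}$ and $L=\widetilde{C\cap F}$. Moreover, for every nonempty compact convex set $M\subseteq F$,
\begin{equation}\label{eq:VolumeFormula}
|M|=\frac{(n(n+1))^{k/2}\sqrt\nu}{k!}\int_{\widetilde M}e^{-\langle y,\xi\rangle}\,dy.
\end{equation}
\end{lemma}

\begin{proof}
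For $y=(x,r)\in H$ we have $\langle y,\xi\rangle=r\sqrt{n+1}$. Hence
\begin{equation}\label{eq:Slice}
F\times\{\sqrt n\}=\big\{y\in H:\langle y,\xi\rangle=\sqrt{n(n+1)}\big\}.
\end{equation}
This hyperplane of $H$ is at distance $\sqrt{n+d^2}$ from the origin, which gives the value of $\Vert\xi\Vert_2$. Integrating over parallel hyperplanes,
$$
\int_{\widetilde M}e^{-\langle y,\xi\rangle}\,dy=\sqrt{n+d^2}\,|M|\int_0^\infty\lambda^ke^{-\lambda\sqrt{n(n+1)}}\,d\lambda,
$$
and \eqref{eq:VolumeFormula} follows. Since the $w_j$ span $H$, \eqref{eq:Projected} shows that $\langle y,\xi\rangle>0$ for all $y\in L\setminus\{0\}$. Such a $y$ is therefore a positive multiple of some $(x,\sqrt n)$ with $x\in F$. The identity $\langle(x,\sqrt n),v_j\rangle=\sqrt{\frac n{n+1}}\,(1-\langle x,u_j\rangle)$ now gives $L=\widetilde{C\cap F}$.
\end{proof}

\section{Volume of sections close to the origin}\label{sec:Near}

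Here we prove Theorem \ref{thm:Near} and Corollary \ref{cor:Simplex}. We begin with an inequality in one variable.

\begin{lemma}\label{lem:OneVariable}
Let $b>0$, $\alpha=\frac b{(1+b)^2}$ and $\theta=1-\frac{1+\alpha}{1+b}$. Then $0<\theta<1$, and the function
$$
g(t)=(1-\theta t^2)\log\frac{1+\alpha t}{\sqrt{1-\theta t^2}}
$$
satisfies $g(t)\geqslant g(1)t^2+\alpha t(1-t)$ on $[-1,1]$, with equality only for $t\in\{0,1\}$.
\end{lemma}

\begin{proof}
Note that $0<\alpha\leqslant\frac14$, $\theta<1$ and $\theta=\alpha b\,\frac{2+b}{1+b}\geqslant\alpha^2$. We use the identities
$$
\log(1+x)=x-x^2\int_0^1\frac{u\,du}{1+xu},\qquad-(1-x)\log(1-x)=x-\sum_{i\geqslant2}\frac{x^i}{i(i-1)},
$$
valid for $|x|<1$, to write $g(t)-\alpha t=t^2(h_1(t)+h_2(t))$, where
$$
h_1(t)=-\alpha^2\int_0^1\frac{u\,du}{1+\alpha tu}-\theta\log(1+\alpha t),\qquad
h_2(t)=\frac\theta2-\frac12\sum_{i\geqslant2}\frac{\theta^it^{2i-2}}{i(i-1)}.
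$$
On $[-1,1]$ we clearly have $h_2(t)\geqslant h_2(1)$, while
$$
h_1'(t)=\alpha^3\int_0^1\frac{u^2\,du}{(1+\alpha tu)^2}-\frac{\theta\alpha}{1+\alpha t}\leqslant\alpha^3\Big(\frac{16}{27}-\frac45\Big)<0.
$$
Therefore $h_1(t)+h_2(t)>h_1(1)+h_2(1)=g(1)-\alpha$ for $t\in[-1,1)$. Multiplying by $t^2$ proves the lemma.
\end{proof}

The main step is a sharp estimate for the integral in \eqref{eq:VolumeFormula} in which $n$ does not appear.

\begin{prop}\label{prop:Cone}
Let $H$ be a Euclidean space of dimension $k+1\geqslant2$. Let $w_j\in H$ be finitely many unit vectors and let $\kappa_j>0$ satisfy $\sum_j\kappa_jw_j\otimes w_j=I_H$. Given $s_j\geqslant1$, set
$$
\xi=\sum_j\kappa_js_jw_j,\qquad L=\{y\in H:\langle y,w_j\rangle\geqslant0\ \ \forall j\}.
$$
If $\Vert\xi\Vert_2^2\geqslant k+1$, then
\begin{equation}\label{eq:Cone}
\int_Le^{-\langle y,\xi\rangle}\,dy\leqslant\frac1{\sqrt{\Vert\xi\Vert_2^2-k}}.
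\end{equation}
If equality holds, then $L$ is the cone generated by an orthonormal basis $f_0,\dots,f_k$ with $\langle\xi,f_i\rangle=1$ for $1\leqslant i\leqslant k$.
\end{prop}

\begin{proof}
Write $\varphi(\zeta)=\int_Le^{-\langle y,\zeta\rangle}dy$ and $\xi_0=\sum_j\kappa_jw_j$. Since $\sum_j\kappa_j=k+1$,
\begin{equation}\label{eq:xi0}
k+1-\Vert\xi_0\Vert_2^2=\sum_j\kappa_j\big(1-\langle\xi_0,w_j\rangle\big)^2\geqslant0.
\end{equation}
Let $b=\Vert\xi-\xi_0\Vert_2$. If $b=0$, then $\Vert\xi\Vert_2^2=k+1$ by \eqref{eq:xi0}, and Lemma \ref{lem:BLcone} with $A=I_H$ and all $\lambda_j=1$ gives $\varphi(\xi)\leqslant1$, as required.

Suppose that $b>0$, and let $\alpha,\theta,g$ be as in Lemma \ref{lem:OneVariable}. Define
$$
f=\frac{\xi-\xi_0}b,\qquad t_j=\langle w_j,f\rangle\in[-1,1],\qquad\mu=\langle\xi_0,f\rangle.
$$
Then
$$
\sum_j\kappa_jt_jw_j=f,\qquad\sum_j\kappa_jt_j^2=1,\qquad\sum_j\kappa_jt_j=\mu.
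$$
As $bf=\sum_j\kappa_j(s_j-1)w_j$ has nonnegative coefficients, $\langle y,f\rangle\geqslant0$ on $L$. Thus the cone does not change if we add the unit vector $f$ to the family $(w_j)$. We apply Lemma \ref{lem:BLcone} to the enlarged family with
\begin{itemize}
\item $a_j=\kappa_j$ and $\lambda_j=1+\alpha t_j>0$ for the vector $w_j$,
\item $a_*=\frac\theta{1-\theta}$ and $\lambda_*=1+\alpha$ for the vector $f$.
\end{itemize}
This choice represents $\xi$, because
$$
\sum_ja_j\lambda_jw_j+a_*\lambda_*f=\xi_0+\Big(\frac{1+\alpha}{1-\theta}-1\Big)f=\xi_0+bf=\xi.
$$
The operator $A=I_H+a_*f\otimes f$ has determinant $\frac1{1-\theta}$ and inverse $I_H-\theta f\otimes f$. Hence $r_j^2=1-\theta t_j^2$ and $r_*^2=1-\theta$. Lemmas \ref{lem:BLcone} and \ref{lem:OneVariable} yield
\begin{align}
-\log\varphi(\xi)&\geqslant-\frac12\log(1-\theta)+\theta\log\frac{1+\alpha}{\sqrt{1-\theta}}+\sum_j\kappa_jg(t_j)\notag\\
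&\geqslant-\frac12\log(1-\theta)+\theta\log\frac{1+\alpha}{\sqrt{1-\theta}}+g(1)+\alpha(\mu-1)\label{eq:UseOfg}\\
&=\log\frac{1+\alpha}{1-\theta}+\alpha(\mu-1)=\log(1+b)+\alpha(\mu-1).\notag
\end{align}
Using $e^x\geqslant1+x$, the definition of $\alpha$ and \eqref{eq:xi0}, we conclude that
\begin{equation}\label{eq:Conclusion}
\frac1{\varphi(\xi)^2}\geqslant(1+b)^2\big(1+2\alpha(\mu-1)\big)=1+2b\mu+b^2\geqslant\Vert\xi_0+bf\Vert_2^2-k.
\end{equation}
This proves \eqref{eq:Cone}.

Now suppose that equality holds. We claim that
\begin{equation}\label{eq:Reduced}
\Vert\xi_0\Vert_2^2=k+1\qquad\text{and}\qquad\varphi(\xi_0)=1.
\end{equation}
For $b=0$ this is clear. For $b>0$, equality in \eqref{eq:Conclusion} gives the first identity, and equality in \eqref{eq:UseOfg} forces $t_j\in\{0,1\}$ for all $j$. So each $w_j$ either equals $f$ or is orthogonal to $f$, the first case occurs, and $\mu=1$. Consequently $L$ is the orthogonal product of the ray generated by $f$ and a cone in $f^\perp$. It follows that $\varphi(\xi)=\varphi(\xi_0)/(1+b)$ and $\Vert\xi\Vert_2^2-k=(1+b)^2$, whence $\varphi(\xi_0)=1$.

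By \eqref{eq:Reduced} and \eqref{eq:xi0}, $\langle\xi_0,w_j\rangle=1$ for all $j$. Identify $H$ with $\R^{k+1}$ so that $\xi_0=(0,\sqrt{k+1})$. Then $w_j=\sqrt{\frac k{k+1}}\,(-u_j',\frac1{\sqrt k})$, where the $u_j'$ are unit vectors which satisfy \eqref{eq:John} in $\R^k$ with weights $\frac k{k+1}\kappa_j$. The body $C'=\{x\in\R^k:\langle x,u_j'\rangle\leqslant1\ \forall j\}$ is thus in John's position. Lemma \ref{lem:Cone}, applied with $n=k$ and $F=\R^k$, shows that $L$ is the cone over $C'\times\{\sqrt k\}$ and that $|C'|=|S_k|\,\varphi(\xi_0)=|S_k|$. By Theorem \ref{thm:VolumeRatio}, $C'$ is an orthogonal image of $S_k$. Therefore $L$ is generated by an orthonormal basis $f_0,\dots,f_k$ with $\xi_0=f_0+\dots+f_k$. If $b>0$, then $f$ generates an extreme ray of $L$, and we may label the basis so that $f=f_0$. In both cases $\xi=(1+b)f_0+f_1+\dots+f_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Near}]
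We may assume that $F$ meets $K$, and we use the notation of Section \ref{sec:Setting}. The condition $d\leqslant d_{n,k}$ is equivalent to $\nu\geqslant k+1$. By Lemma \ref{lem:Cone} and Proposition \ref{prop:Cone},
$$
|K\cap F|\leqslant|C\cap F|\leqslant\frac{(n(n+1))^{k/2}}{k!}\sqrt{\frac\nu{\nu-k}},
$$
which is \eqref{eq:Near}.

If equality holds, then $K\cap F=C\cap F$ and $L$ is generated by a basis $f_0,\dots,f_k$ as in Proposition \ref{prop:Cone}. By \eqref{eq:Slice}, $K\cap F$ is the simplex whose vertices $x_i$ are given by $(x_i,\sqrt n)=\sqrt{n(n+1)}\,f_i/\langle\xi,f_i\rangle$. These vertices satisfy \eqref{eq:Vertices}.

Conversely, suppose that $K\cap F$ is a simplex satisfying \eqref{eq:Vertices}. Normalizing the vectors $(x_i,\sqrt n)$, we get an orthonormal basis $f_0,\dots,f_k$ of $H$ which generates $\widetilde{K\cap F}$. By \eqref{eq:Slice}, $\langle\xi,f_i\rangle=1$ for $i\geqslant1$, and hence $\langle\xi,f_0\rangle=\sqrt{\nu-k}$. The integral in \eqref{eq:VolumeFormula} for $M=K\cap F$ then equals $(\nu-k)^{-1/2}$, so there is equality in \eqref{eq:Near}.

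Finally, let $x_1,\dots,x_k$ be distinct vertices of $S_n$, and let $x_0$ belong to the opposite face, that is, to the convex hull of the other $n+1-k$ vertices. The affine hull $F$ of these points meets $S_n$ in their convex hull, and \eqref{eq:Vertices} holds. When $x_0$ moves from the centroid of that face to one of its vertices, the distance of $F$ from the origin passes continuously from $0$ to $d_{n,k}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Simplex}]
The only points of $S_n$ of norm $n$ are its vertices. If $x_i$ is a vertex and $x\in S_n$, then $\langle x,x_i\rangle=-n$ exactly when the barycentric coordinate of $x$ corresponding to $x_i$ vanishes. So \eqref{eq:Vertices} says that $x_1,\dots,x_k$ are vertices and $x_0$ lies in the opposite face. A $k$-dimensional linear subspace containing $k$ vertices is spanned by them, and it contains the centroid of the opposite face because the sum of all the vertices is $0$.
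\end{proof}

\section{Volume of sections far from the origin}\label{sec:Far}

This section contains the proofs of Theorem \ref{thm:Far} and Corollary \ref{cor:AllDistances}. Part (b) of the theorem depends on the following elementary inequality. We write $x_+=\max\{x,0\}$.

\begin{lemma}\label{lem:Pointwise}
Let $0<\gamma\leqslant\frac1{100}$, and put
$$
\beta=\frac\gamma{1-2\gamma},\qquad\tau=\frac\gamma{\sqrt{1-2\gamma}},\qquad\Lambda=2+\log\frac1\gamma.
$$
If $a,b,x,y\geqslant0$ and $0<t\leqslant4$ satisfy $tx\leqslant a$ and $y^2\leqslant b^2+2ab$, then
$$
x^2\Big(\log\frac t\tau+\frac12\Big)+\Big(\frac12+\beta\Big)y^2\leqslant\frac{1+\beta}\gamma\,ab+3\Lambda(x-y)^2.
$$
\end{lemma}

\begin{proof}
Observe that $\beta\leqslant\frac1{98}$, $\Lambda\geqslant6$, $\beta\Lambda\leqslant\frac18$ and $\log\frac t\tau+\frac12\leqslant\Lambda$. The cases $x=0$ and $y=0$ follow at once. Otherwise $a>0$. By homogeneity in $(a,b,x,y)$ we may take $y=1$, and after decreasing $b$ we may assume that $b^2+2ab=1$. Write $ab=\gamma(1+v)$, so that $v>-1$, and let $\psi=(1+\beta)v$. We have to show that
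\begin{equation}\label{eq:Goal}
x^2\Big(\log\frac t\tau+\frac12\Big)-\frac12\leqslant\psi+3\Lambda(x-1)^2.
\end{equation}
If $\psi\geqslant2\Lambda$, this follows from $\Lambda x^2\leqslant2\Lambda+2\Lambda(x-1)^2$.

Assume that $\psi<2\Lambda$. Then $v_+\leqslant\psi_+\leqslant2\Lambda$ and $2\beta v\leqslant\frac12$. Since $b^2=(1-2\gamma)(1-2\beta v)$, the number $\ell=\log(a/\tau)$ equals $\log(1+v)-\frac12\log(1-2\beta v)$. We have
$$
\log(1+v)\leqslant v-\frac{v^2}{2(1+v_+)},\qquad-\frac12\log(1-2\beta v)\leqslant\beta v+2\beta^2v^2,
$$
and $2\beta^2(1+v_+)\leqslant2\beta^2+\frac\beta2<\frac1{100}$. As $\frac49(1+\beta)^2<\frac{49}{100}$, it follows that
$$
\ell\leqslant\psi-\frac{49}{100}\,\frac{v^2}{1+v_+}\leqslant\psi-\frac{\psi^2}Q,\qquad\text{where }Q=\frac94(1+\psi_+).
$$
Because $t\leqslant a/x$ and $x^2(\frac12-\log x)\leqslant\frac12$, the left-hand side of \eqref{eq:Goal} is at most $\ell x^2$. Moreover,
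$$
\ell x^2-\psi\leqslant2\psi x(x-1)-\psi(x-1)^2-\frac{\psi^2x^2}Q\leqslant(Q-\psi)(x-1)^2.
$$
If $\psi\geqslant0$, then $Q-\psi\leqslant\frac94+\frac52\Lambda\leqslant3\Lambda$. If $\psi<0$, then $Q-\psi\leqslant\frac94+1+\beta\leqslant3\Lambda$. This proves \eqref{eq:Goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Far}]
We start with the example. Since $(k+1)(n-k)\geqslant n$ and $d>d_{n,k}$, we have $d>1$ and $(k+1)d>n$. Let
$$
s=\frac{d-n+k}{(k+1)d-n}.
$$
Direct computation gives
\begin{equation}\label{eq:s}
\begin{aligned}
1-s&=\frac{k(d-1)}{(k+1)d-n},&\qquad1+s&=\frac{k(d+1)-2(n-d)}{(k+1)d-n},\\
1-sd&=\frac{(d-1)(n-d)}{(k+1)d-n},&d+ns&=\frac{(k+1)(d^2-d_{n,k}^2)}{(k+1)d-n}.
\end{aligned}
\end{equation}
In particular $-1<-d/n<s<1$, and $r_{n,k}(d)$ is well defined.

Identify $\R^k$ with the span of $e_1,\dots,e_k$, and let $\theta_0,\dots,\theta_k\in\R^k$ be the outer unit normals of $S_k$. Consider three groups of unit vectors, the weight of each group being shared equally among its members:
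\begin{itemize}
\item $\sqrt{1-s^2}\,\theta_i+se_n$ for $0\leqslant i\leqslant k$, with total weight $m_1=\frac k{1-s^2}$;
\item $\pm\sqrt{1-d^{-2}}\,e_l+\frac1de_n$ for $k<l<n$, with total weight $m_2=\frac{(n-k-1)d^2}{d^2-1}$;
\item $-e_n$, with weight $m_3=m_1s+m_2/d$.
\end{itemize}
The weighted sum of these vectors is $0$. Their weighted second moment matrix is diagonal and its first $n-1$ diagonal entries are $1$. The last entry is
$$
m_1s^2+\frac{m_2}{d^2}+m_3=\frac{ks}{1-s}+\frac{n-k-1}{d-1}=1.
$$
Taking traces, $m_1+m_2+m_3=n$. The weighted sum of $(\langle u,e_n\rangle-s)(\langle u,e_n\rangle-\frac1d)$ over all our vectors $u$ therefore gives
$$
m_3(1+s)\Big(1+\frac1d\Big)=1+\frac{ns}d>0.
$$
So $m_3>0$ and \eqref{eq:John} holds. The polytope defined by the inequalities $\langle x,u\rangle\leqslant1$ is in John's position. On $de_n+\R^k$ the inequalities from the second and third groups hold identically. Those from the first group define a regular simplex of inradius $(1-sd)/\sqrt{1-s^2}$, which equals $r_{n,k}(d)$ by \eqref{eq:s}.

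We turn to the upper bounds, and we may assume that $|K\cap F|>0$. Let $F_0\in G_{n,k}$ be parallel to $F$. Let $z+T(B_2^n\cap F_0)$ be the ellipsoid of maximal volume in $K\cap F$, where $T$ is a positive definite operator on $F_0$. By Theorem \ref{thm:VolumeRatio},
\begin{equation}\label{eq:Ellipsoid}
|K\cap F|\leqslant\det T\cdot|S_k|.
\end{equation}
With $u_j,c_j$ as in \eqref{eq:John} and $p_j=P_{F_0}u_j$, we have
\begin{equation}\label{eq:Constraints}
\sum_jc_jp_j\otimes p_j=I_{F_0},\qquad\Vert Tp_j\Vert_2\leqslant1-\langle z,u_j\rangle.
\end{equation}

To prove (a), let $z_0$ be the point of $F$ closest to the origin. Since $\Vert p_j\Vert_2^2+\langle u_j,z_0/d\rangle^2\leqslant1$, the Cauchy-Schwarz inequality gives $\sqrt{n^2-d^2}\,\Vert p_j\Vert_2\leqslant n+\langle z_0,u_j\rangle$. Thus, by \eqref{eq:Constraints} and \eqref{eq:John},
$$
\sqrt{n^2-d^2}\,\tr T\leqslant\sum_jc_j\big(1-\langle z,u_j\rangle\big)\big(n+\langle z_0,u_j\rangle\big)=n^2-\langle z,z_0\rangle=n^2-d^2.
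$$
Now (a) follows from \eqref{eq:Ellipsoid} and $(\det T)^{1/k}\leqslant\frac1k\tr T$.

For (b) we must show that $\det T\leqslant r_{n,k}(d)^k$. The hypothesis implies $d\geqslant\frac32$, since otherwise $n-\frac32<\frac{n-1}{40}$, which is false for $n\geqslant2$. Let $\rho=\Vert z\Vert_2$. As $z$ is a relative interior point of $K\cap F\subseteq nB_2^n$, we have $d\leqslant\rho<n$. Set
$$
q=\sqrt{\rho^2-1},\qquad\gamma=\frac{n-\rho}{k(\rho+1)}\leqslant\frac1{100},\qquad r=r_{n,k}(\rho),\qquad U=\log\frac{n-d}{n-\rho}\geqslant0,
$$
and take $\beta,\tau,\Lambda$ from Lemma \ref{lem:Pointwise}. Then $r=q\tau\leqslant q$. From the expression
\begin{equation}\label{eq:rFormula}
r_{n,k}(\rho)^2=\frac{(n-\rho)^2}{k\Big(k+2-\frac{2(n-k-1)}{\rho-1}\Big)}
\end{equation}
we see that $r_{n,k}(\rho)/(n-\rho)$ is nonincreasing in $\rho$, so $e^Ur\leqslant r_{n,k}(d)$. It is therefore enough to prove that
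\begin{equation}\label{eq:Enough}
\log\frac{\det T}{r^k}\leqslant kU.
\end{equation}

Suppose first that the largest eigenvalue $\lambda$ of $T$ exceeds $4q$. By \eqref{eq:Constraints}, $\tr T^2\leqslant\sum_jc_j(1-\langle z,u_j\rangle)^2=n+\rho^2$. By \eqref{eq:rFormula}, $kr^2\geqslant\frac{(n-\rho)^2}{n+1}\geqslant n-1-2\rho$. Since $\rho\geqslant\frac32$, it follows that
$$
\tr T^2-kr^2\leqslant(\rho+1)^2\leqslant5q^2.
$$
We apply $\log x\leqslant x/2$ to the largest eigenvalue of $T^2/r^2$ and $\log x\leqslant x-1$ to the others. This gives
$$
2\log\frac{\det T}{r^k}\leqslant\frac{\tr T^2-\lambda^2/2}{r^2}-(k-1)\leqslant\frac{5q^2+r^2-8q^2}{r^2}<0,
$$
so \eqref{eq:Enough} holds in this case.

Suppose now that all the eigenvalues of $T$ are at most $4q$. Define
$$
e=\frac z\rho,\qquad\sigma^2=\Vert P_{F_0}e\Vert_2^2=1-\frac{d^2}{\rho^2},\qquad h_j=\langle u_j,e\rangle,\qquad p_j'=P_{F_0}(u_j-h_je).
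$$
We will apply Lemma \ref{lem:Pointwise} to the numbers
$$
x_j=\Vert p_j\Vert_2,\quad y_j=\Vert p_j'\Vert_2,\quad t_j=\frac{\Vert Tp_j\Vert_2}{qx_j},\quad a_j=\frac{1-\rho h_j}q,\quad b_j=\frac{q(1+h_j)}{\rho+1},
$$
where $t_j=1$ if $p_j=0$. They are admissible: $0<t_j\leqslant4$, $t_jx_j\leqslant a_j$ by \eqref{eq:Constraints}, and $y_j^2\leqslant1-h_j^2=b_j^2+2a_jb_j$. From \eqref{eq:John} and $|x_j-y_j|\leqslant\sigma|h_j|$ we obtain
$$
\sum_jc_jx_j^2=k,\quad\sum_jc_jy_j^2=k-\sigma^2,\quad\sum_jc_j(x_j-y_j)^2\leqslant\sigma^2,\quad\sum_jc_ja_jb_j=k\gamma.
$$
By concavity of the logarithm, $\langle(\log T)\omega,\omega\rangle\leqslant\log\Vert T\omega\Vert_2$ for every unit vector $\omega\in F_0$. Using this, \eqref{eq:Constraints} and then Lemma \ref{lem:Pointwise}, we get
\begin{align*}
\log\frac{\det T}{r^k}&=\sum_jc_j\Big\langle\Big(\log\frac T{q\tau}\Big)p_j,p_j\Big\rangle\leqslant\sum_jc_jx_j^2\log\frac{t_j}\tau\\
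&\leqslant(1+\beta)k+3\Lambda\sigma^2-\frac k2-\Big(\frac12+\beta\Big)(k-\sigma^2)\\
&=\Big(3\Lambda+\frac12+\beta\Big)\sigma^2\leqslant5\sigma^2\log\frac1\gamma.
\end{align*}
It remains to compare the last quantity with $kU$. Let $Z=\frac{k(\rho+1)}{n-d}\geqslant100$. Then $\log\frac1\gamma=U+\log Z$, and
$$
\sigma^2\leqslant\frac{2(\rho-d)}\rho\leqslant\frac{10}3\,\frac{\rho-d}{\rho+1}=\frac{10k}{3Z}\big(1-e^{-U}\big)\leqslant\frac{10k}{3Z}\min\{1,U\}.
$$
Consequently,
$$
5\sigma^2\log\frac1\gamma\leqslant\frac{50}3\,\frac{1+\log Z}Z\,kU\leqslant\frac{1+\log100}6\,kU\leqslant kU,
$$
which proves \eqref{eq:Enough}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:AllDistances}]
Let $\varepsilon=\sqrt{\frac n{(k+1)(n-k)}}\leqslant1$, so that $n/d_{n,k}=(k+1)\varepsilon$. For $d>d_{n,k}$,
$$
\frac{n-d}{k(d+1)}\leqslant\frac{n-d_{n,k}}{k\,d_{n,k}}=\frac{(k+1)\varepsilon-1}k\leqslant\varepsilon\leqslant\sqrt{\frac1k+\frac1{n-k}}.
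$$
If $\min\{k,n-k\}\geqslant2\cdot10^4$, the last quantity is at most $\frac1{100}$. Then Theorem \ref{thm:Far}(b) covers all the distances not covered by Theorem \ref{thm:Near}.

If $k=n-1$ and $d\geqslant99$, then $n-d\leqslant k\leqslant\frac{k(d+1)}{100}$. In this case the example constructed above has $s=1/n$ and no vectors in the second group. The polytope is therefore a copy of $S_n$, and the section is parallel to the facet with outer normal $-e_n$.
\end{proof}

\end{document}
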